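\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\defeq}{\stackrel{\rm{def}}{=}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Generic scattering for 1D NLS with point nonlinearity]{Generic scattering for the 1D nonlinear Schr\"odinger equation with $L^2$ critical point nonlinearity}
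\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The 1D nonlinear Schr\"odinger equation with focusing cubic \emph{point nonlinearity},
$$i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^2\psi=0,$$
is $L^2$ critical, and all of its $H^1$ solutions of negative energy blow up. We prove that blow-up is nevertheless exceptional in the critical topology: the initial data whose solutions are global and scatter in both time directions form an open dense subset of $L^2(\R)$. There is no restriction on the mass. We show that every $H^1$ blow-up solution comes close to a rescaled ground state, with a quantitative rate. We then construct a small incoming wave that removes mass from the ground state by four-wave mixing and makes it disperse, without disturbing the collapse before it arrives. Finitely many such waves suffice to produce a scattering solution.
\end{abstract}

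\maketitle

\section{Introduction}
\label{S:intro}

The subject of this paper is the nonlinear Schr\"odinger equation (NLS)
\begin{equation}
\label{E:NLS}
i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^2\psi=0,\qquad x\in\R,
\end{equation}
in which $\delta$ is the Dirac mass at $x=0$. A solution is thus a free wave on each half-line. It is continuous at the origin, and $\partial_x\psi$ jumps there by $-|\psi(0,t)|^2\psi(0,t)$. This is the case $p=3$ of the family with nonlinearity $\delta|\psi|^{p-1}\psi$ studied by Adami \& Teta \cite{AT} and Holmer \& Liu \cite{HL1,HL2}. The conserved mass and energy are
$$M(\psi)=\|\psi\|_{L^2}^2,\qquad E(\psi)=\tfrac12\|\psi_x\|_{L^2}^2-\tfrac14|\psi(0)|^4 .$$
The symmetry $\psi\mapsto\lambda^{1/2}\psi(\lambda x,\lambda^2t)$ preserves the mass, so the equation is $L^2$ critical. It has the ground state solution $e^{it}Q$, where
$$Q(x)=\sqrt2\,e^{-|x|},\qquad M(Q)=2,\qquad E(Q)=0,$$
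and $Q$ is an optimizer in the inequality
\begin{equation}
\label{E:GN}
|f(0)|^2\le\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}
Holmer \& Liu \cite{HL1} proved that $H^1$ solutions with $M<2$ are global and that those with $E<0$ blow up in finite time. In particular, a nonempty open subset of $H^1$ consists of blow-up data.

The main question in this line of work is which behavior is typical above the ground state mass. For the standard $L^2$ critical equation $i\partial_tu+\Delta u+|u|^{4/d}u=0$, solutions below the ground state mass scatter \cite{Dod}. Slightly above it there is the log-log blow-up of Perelman \cite{Per} and Merle \& Rapha\"el \cite{MR1,MR2}, which is stable in $H^1$. In dimension two it is also stable in $H^s$ for every $s>0$, by Colliander \& Rapha\"el \cite{CR}, and under certain random $L^2$ perturbations, by Fan \& Mendelson \cite{FM}; see \cite{MMSZ} for rough log-log solutions in higher dimensions. Instability is known for special solutions with the pseudoconformal rate \cite{Mer,MRS}. At large mass, the recent papers \cite{KwK,Zha} exclude the self-similar rate and describe the limiting mass distribution. These results leave open whether blow-up is stable in the critical space $L^2$ itself.

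We settle this for \eqref{E:NLS}, at all masses. The equation is locally well-posed in $L^2$ (see \S\ref{S:L2}). Write $U(t)=e^{it\partial_x^2}$. Let $\cS$ be the set of $\psi_0\in L^2(\R)$ for which the solution is global and $\int_\R|\psi(0,t)|^4\,dt<\infty$. For such data, $U(-t)\psi(t)$ converges in $L^2$ as $t\to\pm\infty$; that is, the solution \emph{scatters}.

\begin{theorem}[generic global existence and scattering]
\label{T:main}
The set $\cS$ is open and dense in $L^2(\R)$.
\end{theorem}

The proof is completed in \S\ref{S:density}. The content of the theorem is the density. Every blow-up solution, whatever its mass and rate, can be turned into a global scattering solution by an arbitrarily small change of its initial value in $L^2$. The same holds for every global solution that does not scatter. By the result of \cite{HL1} just quoted, the theorem is false with $H^1$ in place of $L^2$.

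Scattering for point nonlinearities was previously proved below the ground state for $p>3$ \cite{AFH}, and for all $L^2$ data in the defocusing cubic case \cite{HKV}. We know of no earlier density result above the ground state mass, either for \eqref{E:NLS} or for the standard equation. Theorem \ref{T:main} concerns category and not measure, and our method does not apply as it stands to the standard equation.

The mechanism is suggested by \cite{HL2}. There the self-similar profiles for $p>3$ are found explicitly, and their rate parameter tends to zero as $p\searrow3$. One therefore expects that for $p=3$ the collapsing core approaches $Q$, so that its mass exceeds the threshold by less and less. Removing a little mass from the core at a late time should then stop the collapse. Our first step is a quantitative form of this approach to $Q$.

\begin{theorem}[approach to the ground state]
\label{T:approach}
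Let $\psi$ be an $H^1$ solution of \eqref{E:NLS} on $[0,T)$ that blows up at $T<\infty$. There are $t_n\nearrow T$, $\lambda_n\to0$ and $\gamma_n\in\R$ such that $\Omega_n\defeq(T-t_n)/\lambda_n^2\to\infty$ and
\begin{gather}
\label{E:approach1}
\lambda_n^{1/2}e^{-i\gamma_n}\psi(\lambda_ny,t_n)=Q(y)+\eps_n(y),\qquad\|\eps_n'\|_{L^2}\le C\Omega_n^{-1/8},\\
\label{E:approach2}
(T-t)|\psi(0,t)|^4\le C\Omega_n\qquad\text{for }0\le t\le t_n .
\end{gather}
Here $C$ is an absolute constant.
\end{theorem}

We prove this in \S\ref{S:limits} and \S\ref{S:approach}. The limit is identified with the Titchmarsh convolution theorem, following the strategy of Komech \& Komech \cite{KK} for the Klein--Gordon equation. In our setting the spectrum of the limit is at first only known to lie in a half-line, and an analytic continuation argument is needed to make it compact. The rate comes from the local virial estimate of Merle \& Rapha\"el \cite{MR1}, whose coercivity can be checked by hand for \eqref{E:NLS}.

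There are two obstacles to acting on the core by changing the initial data. First, the value at $x=0$ of a free wave contains only negative time frequencies, whereas $e^{it}Q$ has frequency $+1$. We use two waves with frequencies $-\omega$ and $-2\omega-1$, whose cubic interaction has frequency $+1$. Second, a function $g\neq0$ with only negative frequencies satisfies $\int\log|g|\,(1+t^2)^{-1}dt>-\infty$. It cannot vanish before its intended arrival time, or even decay exponentially. Its early tail acts on the whole preceding collapse, along which perturbations may be strongly amplified. The bound \eqref{E:approach2} limits this amplification to a power of $e^{\Phi_X}$, where $X\approx\Omega_n$ and
$$\Phi_X(t)\defeq X\log(1+|t|/X).$$
A tail that beats this weight can be had at the price of a frequency $\omega\sim\log X$.

\begin{theorem}[a small wave disperses the ground state]
\label{T:kick}
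Let $0<a\le1$, and let $K$ exceed a certain absolute constant. There is $C=C(a,K)$ such that, for every sufficiently large integer $X$, there are $\omega\in[C^{-1}\log X,\,C\log X]$ and $\phi\in H^1$ with the following properties. First,
\begin{equation}
\label{E:kick1}
\|\phi\|_{L^2}\le5a,\qquad|(U(t)\phi)(0)|\le Ce^{-K\Phi_X(t)}\quad\text{for all }t\in\R .
\end{equation}
Next, put $t_-=-\omega^{4/5}$ and let $u$ be the solution of \eqref{E:NLS} with $u(t_-)=e^{it_-}Q+U(t_-)\phi$. Then $u$ exists on $[t_-,\infty)$ and
\begin{equation}
\label{E:kick2}
\int_{t_-}^\infty|u(0,t)|^4\,dt\le6\omega^{4/5}.
\end{equation}
Finally, for $t\ge\omega$ the function $V(t)=U(-t)u(t)-\phi$ satisfies
\begin{equation}
\label{E:kick3}
\big|\|V(t)\|_{L^2}^2-2\big|\le C\omega^{-3/4},\qquad\|xV(t)\|_{L^2}+\|\partial_xV(t)\|_{L^2}\le\omega .
\end{equation}
\end{theorem}

The proof is in \S\ref{S:kick}. The two theorems fit together because \eqref{E:kick2} allows errors to grow only by a factor $e^{C\omega^{4/5}}$, while the error in \eqref{E:approach1} has size $e^{-c\omega}$. So a small perturbation forces any blow-up solution to give up the mass of one ground state as outgoing radiation. By Bessel's inequality this can happen only finitely many times. The pseudoconformal symmetry then takes care of infinite times.

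\section{The equation in $L^2$}
\label{S:L2}

This section collects the basic tools. We write $\|f\|$ for the $L^2_x$ norm, $(f,g)=\int f\bar g\,dx$, and $\la f,g\ra=\Re(f,g)$. The Fourier transform is $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, and likewise in time. The \emph{spectrum} of a function of time is the support of its Fourier transform. For a solution $\psi$ we always put
$$q(t)=\psi(0,t),\qquad N=F(q)\defeq|q|^2q,\qquad\Psi(t)=U(-t)\psi(t),$$
and indices on $\psi$ carry over to $q$, $N$ and $\Psi$.

Let $\Tr\phi(t)=(U(t)\phi)(0)$. Its adjoint is $\Tr^*N=\int U(-s)\delta\,N(s)\,ds$, and $\widehat{\Tr^*N}(\xi)=\hat N(-\xi^2)$. With $\|g\|_{\dot H^{1/4}}^2=\frac1{2\pi}\int|\nu|^{1/2}|\hat g|^2d\nu$, a change of variables gives
\begin{equation}
\label{E:Sigma}
\|\partial_x\Tr^*N\|\le\|N\|_{\dot H^{1/4}},\qquad\|x\Tr^*N\|\le2\|tN\|_{\dot H^{1/4}} .
\end{equation}
If $g\in L^2$ has compact spectrum in $(-\infty,0)$, then
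\begin{equation}
\label{E:lift}
\hat\phi(\xi)=|\xi|\,\hat g(-\xi^2)\quad\Longrightarrow\quad\Tr\phi=g,\quad\|\phi\|=\|g\|_{\dot H^{1/4}} .
\end{equation}
Let $\cH$ be the set of $h$ with $\hat h\in C_c^\infty(\R\setminus\{0\})$. By \eqref{E:lift}, $\Tr\cH$ is the set of $\varphi$ with $\hat\varphi\in C_c^\infty((-\infty,0))$.

Put $k(t)=i(4\pi it)^{-1/2}\one_{t>0}$. The operator $\Tr\Tr^*$ has kernel $(4\pi i(t-s))^{-1/2}$, so the Hardy--Littlewood--Sobolev inequality gives
\begin{equation}
\label{E:HLS}
\|\Tr\phi\|_{L^4}\le C\|\phi\|,\qquad\|\Tr^*N\|+\|k*N\|_{L^4}\le C\|N\|_{L^{4/3}} .
\end{equation}
Duhamel's formula for \eqref{E:NLS}, and its value at $x=0$, read
\begin{equation}
\label{E:Volterra}
\Psi(t)=\Psi(t_0)+i\Tr^*(\one_{[t_0,t]}N),\qquad q=\Tr\Psi(t_0)+k*(\one_{t>t_0}F(q))
\end{equation}
for $t\ge t_0$. In particular,
\begin{equation}
\label{E:pairing}
\frac d{dt}(\Psi(t),h)=iN(t)\overline{\Tr h(t)}\qquad\text{for }h\in L^2 .
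\end{equation}
For $L^2$ data we take \eqref{E:Volterra}, with $q\in L^4_{\rm loc}$, as the definition of a solution. By \eqref{E:HLS} and contraction in $L^4$, each $\psi_0\in L^2$ has a unique maximal solution on an interval $[0,T_+(\psi_0))$. If $q\in L^4(0,T_+)$, then $\Psi(t)$ converges as $t\nearrow T_+$, and so $T_+=\infty$. Negative times are handled by the symmetry $\psi(x,t)\mapsto\overline{\psi(x,-t)}$.

\begin{lemma}[stability]
\label{L:stability}
There is an absolute constant $C_*$ with the following property. Let $\psi$ be a solution on $I=[t_0,t_1]$, let $\phi\in L^2$, and suppose that
$$\eta\defeq\Big\|\exp\Big(C_*\int_t^{t_1}|q|^4\Big)\Tr\phi(t)\Big\|_{L^4_t(I)}\le C_*^{-1}.$$
Then the solution $\psi^\flat$ with $\Psi^\flat(t_0)=\Psi(t_0)+\phi$ exists on $I$, and
$$\|q^\flat-q\|_{L^4(I)}+\sup_I\|\Psi^\flat-\Psi-\phi\|\le C_*\eta .$$
The same holds with $t_1=\infty$ if $q\in L^4(t_0,\infty)$.
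\end{lemma}

\begin{proof}
Let $\kappa$ be a small constant. Split $I$ into consecutive intervals $I_1,\dots,I_m$ with $\int_{I_j}|q|^4=\kappa$ for $j\ge2$ and $\int_{I_1}|q|^4\le\kappa$. If $C_*\kappa\ge\log4$, then $\|\Tr\phi\|_{L^4(I_j)}\le4^{j-m}\eta$. Let $x_j=\|q^\flat-q\|_{L^4(I_j)}$ and $s_j=x_1+\dots+x_j$. As long as all $x_j\le\kappa^{1/4}$, we have $\|N^\flat-N\|_{L^{4/3}(I_j)}\le C\kappa^{1/2}x_j$. Then \eqref{E:HLS} gives $x_j\le4^{j-m}\eta+\frac12s_j$, that is, $s_j\le2s_{j-1}+2\cdot4^{j-m}\eta$. Hence $s_m\le4\eta$. A continuity argument justifies the assumption on the $x_j$ and gives existence on $I$. The bound on $\Psi^\flat$ follows from \eqref{E:HLS}.
\end{proof}

We use the following facts from \cite{AT,HL1}. Data in $H^1$ have solutions that are continuous in $H^1$ and conserve $M$ and $E$. If the $H^1$ lifespan $T$ is finite, then $\|\psi_x(t)\|\to\infty$ as $t\nearrow T$, and hence $|q(t)|\to\infty$. If the initial value also has finite variance, then $\partial_t^2\|x\psi\|^2=16E$. Since $U(t)xU(-t)=x+2it\partial_x$, this says that
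\begin{equation}
\label{E:pc}
\|x\Psi(t)\|^2-2t^2|q(t)|^4\quad\text{is constant}.
\end{equation}

For $H^1$ data, the $H^1$ lifespan equals $T_+$. Indeed, suppose that an $H^1$ solution on $[0,T)$, $T<\infty$, has $q\in L^4(0,T)$. Apply \eqref{E:Volterra} with $t_0$ close to $T$. The term $\Tr\Psi(t_0)$ is bounded, and $\|k*F(q)\|_{L^8}\le C\|q\|_{L^4}^2\|q\|_{L^8}$. Hence $q\in L^8(t_0,T)$. Since $k\in L^{8/5}_{\rm loc}$, it follows that $q$ is bounded, so the $H^1$ solution continues past $T$. By approximation and Lemma \ref{L:stability}, $L^2$ solutions conserve mass.

The next estimate controls $N$ by the mass alone.

\begin{lemma}
\label{L:flux}
Let $\psi$ be a solution on $[t_1,t_2]$, let $I\supset[t_1,t_2]$ be an unbounded interval, and let $\varphi\in W^{1,1}(I)$. Then
$$\Big|\int_{t_1}^{t_2}N\bar\varphi\,dt\Big|\le C\|\psi\|\int_I(|\varphi|+|\varphi'|)\,dt .$$
\end{lemma}

\begin{proof}
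Take $\chi\in C_c^\infty$ with $\chi(0)=1$. Then $iN=\frac d{dt}(\psi,\chi)-i(\psi,\chi'')$. Integrate by parts and use $\sup_I|\varphi|\le\int_I|\varphi'|$.
\end{proof}

\begin{lemma}[pseudoconformal symmetry]
\label{L:pc}
Let $\psi_0\in L^2$. Its solution is global forward in time with $q\in L^4(0,\infty)$ if and only if $T_+(e^{-ix^2/4}\psi_0)>1$.
\end{lemma}

\begin{proof}
For $0<t<1$ let $t'=t/(1-t)$ and $q^\sharp(t)=(1-t)^{-1/2}q(t')$. The formula for the kernel of $U(t)$ gives
\begin{gather*}
\Tr(e^{-ix^2/4}\psi_0)(t)=(1-t)^{-1/2}\Tr\psi_0(t'),\\
k(t'-s')=(1-t)^{1/2}(1-s)^{1/2}k(t-s).
\end{gather*}
So $q$ solves \eqref{E:Volterra} on $(0,\infty)$ with data $\psi_0$ exactly when $q^\sharp$ solves it on $(0,1)$ with data $e^{-ix^2/4}\psi_0$. Moreover $\int_0^1|q^\sharp|^4=\int_0^\infty|q|^4$.
\end{proof}

\section{Rescaled limits at the blow-up time}
\label{S:limits}

Here we carry out the qualitative half of the proof of Theorem \ref{T:approach}. Let $\psi$ be an $H^1$ solution that blows up at $T<\infty$. Given $s_n\to T$ and $\mu_n\to0$, put
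\begin{equation}
\label{E:rescale}
\psi_n(x,t)=\mu_n^{1/2}\psi(\mu_nx,s_n+\mu_n^2t),\qquad T_n^-\defeq-\frac{s_n}{\mu_n^2}\le t<T_n\defeq\frac{T-s_n}{\mu_n^2}.
\end{equation}
Note that $T_n^-\to-\infty$ and $E(\psi_n)=\mu_n^2E(\psi)\to0$.

\begin{proposition}
\label{P:limits}
Suppose that $\inf_n|q_n(0)|>0$, and that $|q_n|$ is bounded on $[T_n^-,L_n]$ uniformly in $n$, where $0\le L_n<T_n$.
\begin{enumerate}
\item[(a)] Then $T_n\to\infty$.
\item[(b)] If $L_n\to\infty$, then along a subsequence $q_n(0)\to c\neq0$ and $\partial_x\psi_n(0)\to\partial_x(ce^{-|c|^2|x|/2})$ in $L^2$.
\end{enumerate}
\end{proposition}

Part (a) excludes the self-similar rate; compare \cite{KwK}. We will use three classical theorems.
\begin{itemize}
\item A bounded continuous function has spectrum in $[0,\infty)$ if and only if its Poisson extension to the upper half-plane $\C_+$ is holomorphic. Such a function cannot vanish on an interval unless it is zero.
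\item (Krein, see \cite[Lecture 16]{Lev}.) An entire function that is a quotient of bounded holomorphic functions in each of the upper and lower half-planes is of exponential type. If it is also bounded on $\R$, its spectrum is therefore compact.
\item (Titchmarsh, see \cite[Theorem 4.3.3]{Hor}.) For compactly supported distributions, the convex hull of the support of a convolution is the sum of the convex hulls of the supports.
\end{itemize}

\begin{proof}
We pass to subsequences freely.

\emph{Step 1: the limit does not radiate.} For $\chi\in C_c^\infty(\R\setminus\{0\})$, the function $(\psi(t),\chi)$ is Lipschitz on $[0,T)$. Hence $\psi(t)$, and with it $\Psi(t)$, has a weak limit in $L^2$ as $t\nearrow T$. Fix $h\in\cH$. Undoing the scaling gives $(\Psi_n(t),h)=(\Psi(s_n+\mu_n^2t),h_n)$, where $\|h_n\|=\|h\|$ and $\hat h_n$ is supported in $|\xi|\ge c_h/\mu_n$. Thus $h_n\rightharpoonup0$, and
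\begin{equation}
\label{E:norad}
(\Psi_n(T_n^-),h)\to0,\qquad\lim_{t\nearrow T_n}(\Psi_n(t),h)\to0\qquad\text{as }n\to\infty .
\end{equation}
By Lemma \ref{L:flux} and its proof, the improper integrals $\varphi\mapsto\int_{T_n^-}^{T_n}N_n\bar\varphi$ exist and form a bounded sequence of functionals on $W^{1,1}(\R)$. Let $N_\infty$ be a weak-$*$ limit. By \eqref{E:pairing} and \eqref{E:norad}, it vanishes on $\Tr\cH$. So its spectrum lies in $[0,\infty)$.

By conservation of energy, $\psi_n$ is bounded in $H^1$ on $[T_n^-,L_n]$, and $\partial_t\psi_n$ is bounded in $H^{-1}$. Hence $\psi_n$ converges, locally uniformly in $(x,t)$ and weakly in $H^1$ for each $t$, to a function $u$. This holds on $t\le0$ in all cases, and on $t\in\R$ in case (b). For the rest of the proof, $q(t)=u(0,t)$ and $N=F(q)$ refer to the limit. They are bounded and continuous, $q(0)\ne0$, and $N_\infty=N$ on the interior of the time interval where $u$ is defined.

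If $T_n$ were bounded along a subsequence, $N_\infty$ would vanish on a half-line. Its convolution with any test function would be bounded, have spectrum in $[0,\infty)$ and vanish on a half-line. Then $N_\infty=0$, contradicting $q(0)\ne0$. This proves (a).

\emph{Step 2: extension to $\C_+$.} Assume now that $L_n\to\infty$. Then $u\in L^\infty(\R;H^1)$ solves \eqref{E:NLS} in $H^{-1}$, so its mass is constant. Since $E(\psi_n)\to0$, we have $2\|u_x(t)\|^2\le|q(t)|^4$. A zero of $q$ would therefore force $u\equiv0$. So $q$ has no real zeros.

From \eqref{E:pairing}, the first limit in \eqref{E:norad}, and Lemma \ref{L:flux} (to control the contribution of very negative times), we obtain $(U(-t)u(t),h)=i\int_{-\infty}^tN\,\overline{\Tr h}$ for $h\in\cH$. Replacing $h$ by $U(-t)h$,
$$(u(t),h)=i\int_{-\infty}^0N(t+s)\overline{\Tr h(s)}\,ds .$$
So $t\mapsto(u(t),h)$ has spectrum in $[0,\infty)$. As $\cH$ is dense in $H^{-1}$, the Poisson extension $u(z)$ is a bounded holomorphic $H^1$-valued function on $\C_+$. The extensions $q(z)$ and $N(z)$ are bounded and holomorphic on $\C_+$ and continuous on its closure, and $i\partial_zu+u_{xx}+\delta N(z)=0$. Along a vertical line, traversed downward, this is a heat equation. Thus for $t\in\R$ and $0<y<Y$,
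\begin{equation}
\label{E:heat}
u(t+iy)=e^{(Y-y)\partial_x^2}u(t+iY)+\int_y^Ye^{(y'-y)\partial_x^2}\delta\;N(t+iy')\,dy' .
\end{equation}
At $x=0$ this becomes
\begin{equation}
\label{E:Abel}
q(t+iy)=R(y)+\int_y^Y\frac{N(t+iy')}{\sqrt{4\pi(y'-y)}}\,dy',
\end{equation}
where $R$ is real analytic on $(-\infty,Y)$.

\emph{Step 3: $q$ is entire.} On the real axis $\bar q=N/q^2$, and $q\neq0$. Hence
\begin{equation}
\label{E:reflect}
q(z)\defeq\overline{N(\bar z)/q(\bar z)^2},\qquad\Im z<0,
\end{equation}
continues $q$ to a meromorphic function on $\C$. Likewise $N(z)=q(z)^2\,\overline{q(\bar z)}$ continues $N$.

Suppose that $N$ has a pole on the line $\Re z=t$. Let $t+iy_0$, $y_0<0$, be the highest one, and write $N(t+iy)\sim c_0(y-y_0)^{-j}$ with $j\ge1$ and $c_0\ne0$. The right side of \eqref{E:Abel} is real analytic on $(y_0,Y)$, so the identity holds on that whole interval. Letting $y\searrow y_0$, we find
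$$q(t+iy)\sim c_0(y-y_0)^{\frac12-j}\int_1^\infty\frac{s^{-j}\,ds}{\sqrt{4\pi(s-1)}} .$$
A meromorphic function cannot have half-integer order. So $N$ is entire. Then \eqref{E:Abel} holds for all $y<Y$, and $q$ has no poles either.

\emph{Step 4: $q$ has a single frequency.} By \eqref{E:reflect} and Krein's theorem, $q$ has compact spectrum. Let $[\alpha,\beta]\subset[0,\infty)$ be its convex hull. By Titchmarsh's theorem, the spectrum of $N=q^2\bar q$ contains $2\beta-\alpha$.

On the other hand, let $\hat\varphi\in C_c^\infty((0,\infty))$. Test \eqref{E:NLS} against $\int e^{i\nu t-\sqrt\nu|x|}\hat\varphi(\nu)\,d\nu$, which is a free wave for $x\neq0$. This gives $\hat N=2\sqrt\nu\,\hat q$ on $(0,\infty)$. So $N$ has no spectrum above $\beta$, and $\alpha=\beta$. Since $q$ is bounded, $q=ce^{i\beta t}$ with $c\neq0$, and $N=|c|^2q$.

Let $y\to0$ and $Y\to\infty$ in \eqref{E:heat}. The first term tends to zero in $L^\infty$. The integral diverges at $x=0$ if $\beta=0$, so $\beta>0$, and
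$$u=N(t)(\beta-\partial_x^2)^{-1}\delta=\frac{|c|^2}{2\sqrt\beta}\,ce^{i\beta t}e^{-\sqrt\beta|x|}.$$
Setting $x=0$ gives $2\sqrt\beta=|c|^2$. Finally,
$$\|\partial_x\psi_n(0)\|^2=2E(\psi_n)+\tfrac12|q_n(0)|^4\to\tfrac12|c|^4=\|u_x(0)\|^2,$$
so the weak convergence of $\partial_x\psi_n(0)$ is strong.
\end{proof}

\section{Rate of approach to the ground state}
\label{S:approach}

We now finish the proof of Theorem \ref{T:approach}. At times when $q(t)\neq0$, let
$$\mu(t)=\frac2{|q(t)|^2},\qquad d(t)=\big\|\partial_y\big(\mu^{1/2}e^{-i\arg q}\psi(\mu y,t)-Q(y)\big)\big\| .$$
The function being differentiated vanishes at $y=0$. The conclusion of Proposition \ref{P:limits}(b) implies $d(s_n)\to0$. Put
$$\Lambda=\tfrac12+y\partial_y,\qquad Q_b=e^{-iby^2/4}Q,\qquad A=Q(0)=\sqrt2 .$$
Direct computation gives $\|yQ\|=1$ and
\begin{equation}
\label{E:Qb}
Q_b''=Q_b-ib\Lambda Q_b-A^3\delta+\tfrac14b^2y^2Q_b .
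\end{equation}
The following lemma adapts the local virial estimate of \cite{MR1}. It does not require the mass to be close to $2$.

\begin{lemma}
\label{L:modulation}
There are absolute constants $\sigma_0,c,C>0$ with the following property. Let $\psi$ be an $H^1$ solution on an interval where $q\neq0$, $d\le\sigma\le\sigma_0$ and $\mu^2|E|\le\sigma_0$. Then there are $C^1$ functions $\lambda,\tilde\lambda,\gamma,b$ of time such that
$$\psi(x,t)=\lambda^{-1/2}e^{i\gamma}(Q_b+\eps)(x/\lambda,t)$$
and, with $\cE=\|\eps'\|^2+|\eps(0)|^2$ and $d\tau=\lambda^{-2}dt$,
\begin{gather}
\label{E:mod0}
|\lambda/\mu-1|+|\tilde\lambda/\mu-1|+|b|+\cE^{1/2}\le C\sigma,\\
\label{E:mod1}
|\tilde\lambda_\tau/\tilde\lambda+b|\le C(\cE+b^2),\\
\label{E:mod2}
\tilde\lambda\,\partial_\tau(b/\tilde\lambda)\ge c(\cE+b^2)-C\lambda^2|E| .
\end{gather}
\end{lemma}

\begin{proof}
Since $|\eps(y)|\le(1+|y|^{1/2})\cE^{1/2}$, the pairing of $\eps$ with an exponentially decaying function is $O(\cE^{1/2})$.

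\emph{Step 1: decomposition.} We impose
\begin{equation}
\label{E:orth}
\la\eps,\Lambda Q_b\ra=\la\eps,i\Lambda Q_b\ra=\la\eps,i\Lambda^2Q_b\ra=0 .
\end{equation}
At the ground state, varying $\lambda$, $\gamma$ and $b$ changes $\eps$ by multiples of $\Lambda Q$, $iQ$ and $iy^2Q$. We have
$$\la Q,\Lambda Q\ra=0,\qquad\la y^2Q,\Lambda Q\ra=-1,\qquad\la Q,\Lambda^2Q\ra=-\|\Lambda Q\|^2 .$$
So the implicit function theorem gives the parameters, with the bounds in \eqref{E:mod0} on $\lambda$, $b$ and $\cE$. The parameters are $C^1$ in time, because $\psi\in C^1_tH^{-1}$ and the test functions in \eqref{E:orth} are $C^1$ functions of the parameters with values in $H^1$.

Write $\eps(0)=e=e_1+ie_2$, $m_1=\lambda_\tau/\lambda+b$ and $m_2=\gamma_\tau-1$. By \eqref{E:Qb},
\begin{multline}
\label{E:eps}
i\eps_\tau+\eps''-\gamma_\tau\eps-i\frac{\lambda_\tau}\lambda\Lambda\eps+\delta\,(F(A+e)-A^3)\\
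=-\tfrac14(b_\tau+b^2)y^2Q_b+m_2Q_b+im_1\Lambda Q_b .
\end{multline}
Pair this with $\Lambda Q_b$, $i\Lambda Q_b$ and $\Lambda^2Q_b$. By \eqref{E:orth}, the terms containing $\eps_\tau$ are $O(|b_\tau|\cE^{1/2})$. The right sides form a linear system for $(b_\tau+b^2,m_1,m_2)$ that is invertible at $b=0$. Hence
\begin{equation}
\label{E:crude}
|b_\tau+b^2|+|m_1|+|m_2|\le C\cE^{1/2}.
\end{equation}

Next pair \eqref{E:eps} with $iy^2Q$. We have $(y^2Q)''-y^2Q=4\Lambda Q$, and $\la\eps,i\Lambda Q\ra=O(|b|\cE^{1/2})$. Using \eqref{E:crude}, we obtain
$$\partial_\tau\la\eps,y^2Q\ra+m_1=O(\cE+|b|\cE^{1/2}).$$
So $\tilde\lambda\defeq\lambda\exp\la\eps,y^2Q\ra$ satisfies \eqref{E:mod0} and \eqref{E:mod1}.

\emph{Step 2: the virial identity.} Consider again the pairing of \eqref{E:eps} with $\Lambda Q_b$. The terms with $\gamma_\tau$ and $\lambda_\tau$ on the left vanish by \eqref{E:orth}, and so do the terms with $m_1$ and $m_2$ on the right. What remains is
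$$\tfrac14(b_\tau+b^2)=\la\eps,(\Lambda Q_b)''\ra+\tfrac12A\Re(F(A+e)-A^3)+O(|b_\tau|\cE^{1/2}).$$
Now $(\Lambda Q_b)''=\Lambda(Q_b'')+2Q_b''$ and $\Lambda\delta=-\frac12\delta$. So \eqref{E:Qb} and \eqref{E:orth} give
$$\la\eps,(\Lambda Q_b)''\ra=\tfrac12A^3e_1-2\la\eps',Q_b'\ra+O(b^2\cE^{1/2}).$$
We eliminate $\la\eps',Q_b'\ra$ by conservation of energy,
\begin{equation}
\label{E:energy}
2\lambda^2E=\tfrac14b^2+2\la\eps',Q_b'\ra+\|\eps'\|^2-\tfrac12(|A+e|^4-A^4),
\end{equation}
and expand
\begin{align*}
\Re F(A+e)-A^3&=3A^2e_1+A(3e_1^2+e_2^2)+O(|e|^3),\\
|A+e|^4-A^4&=4A^3e_1+2A^2(3e_1^2+e_2^2)+O(|e|^3).
\end{align*}
The terms linear in $e_1$ cancel, as do the terms $\frac14b^2$. We arrive at
\begin{equation}
\label{E:virial}
\tfrac14\big(1+O(\cE^{1/2})\big)b_\tau=H(\eps)-2\lambda^2E+O(\cE^{3/2}+b^2\cE^{1/2}),
\end{equation}
where $H(\eps)\defeq\|\eps'\|^2-3e_1^2-e_2^2$.

\emph{Step 3: coercivity.} If $f\in H^1$ is real and $\theta(y)$ is $e^{-y}$ times a polynomial, with $\theta(0)=1$, then
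$$2f(0)=-\int f'(y)\,(\sgn y)\,\theta(|y|)\,dy-\int f(y)\,\theta'(|y|)\,dy .$$
Therefore
\begin{equation}
\label{E:dual}
|f(0)|\le\Big(\frac12\int_0^\infty\theta^2\Big)^{1/2}\|f'\|+\frac12\Big|\int f(y)\theta'(|y|)\,dy\Big| .
\end{equation}
For $y>0$ we have $\Lambda Q=(\frac12-y)Q$ and $\Lambda^2Q=(\frac14-2y+y^2)Q$. Take
$$\theta_1=(1-y)e^{-y},\qquad\theta_2=(1+3y-2y^2)e^{-y}.$$
Then $A\theta_1'=-\frac32Q-\Lambda Q$ and $A\theta_2'=3\Lambda Q+2\Lambda^2Q$. Also $\int_0^\infty\theta_1^2=\frac14$ and $\int_0^\infty\theta_2^2=\frac74$.

Apply \eqref{E:dual} to $\Re\eps$ with $\theta_1$ and to $\Im\eps$ with $\theta_2$. By \eqref{E:orth},
\begin{align*}
|e_1|&\le\sqrt{1/8}\,\|\Re\eps'\|+C|\la\eps,Q\ra|+C|b|\cE^{1/2},\\
|e_2|&\le\sqrt{7/8}\,\|\Im\eps'\|+C|b|\cE^{1/2}.
\end{align*}
Since $\la\eps',Q'\ra-A^3e_1=-\la\eps,Q\ra$, the identity \eqref{E:energy} gives $|\la\eps,Q\ra|\le C(\lambda^2|E|+b^2+\cE)$. Because $3/8<1$ and $7/8<1$, we conclude that
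$$H(\eps)\ge c\cE-C(\lambda^4E^2+b^4)$$
when $\sigma_0$ is small. Then \eqref{E:virial} gives $b_\tau\ge c\cE-C(\lambda^2|E|+b^4)$, with a smaller $c$. By \eqref{E:mod1},
$$\tilde\lambda\,\partial_\tau(b/\tilde\lambda)=b_\tau+b^2+O\big(|b|(\cE+b^2)\big),$$
and \eqref{E:mod2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:approach}]
Let $\Omega(t)=\frac14(T-t)|q(t)|^4$. Since $|q(t)|\to\infty$, there are times $s_n\to T$ with $|q(s_n)|=\max_{[0,s_n]}|q|$. Proposition \ref{P:limits}(a), with $\mu_n=\mu(s_n)$ and $L_n=0$, shows that $\Omega$ is unbounded.

We select new times by a doubling argument, in the manner of \cite{PQS}. For large $n$, let $s_n$ be the first time at which $\Omega=2^n$. Then $s_n\nearrow T$. Since $\sum2^{-n/2}<\infty$, there are infinitely many $n$ with
$$s_{n+1}-s_n\ge2^{-n/2}(T-s_n);$$
otherwise $T-s_n$ would not tend to zero. We keep only these $n$, and define $\psi_n$ by \eqref{E:rescale} with $\mu_n=\mu(s_n)$. Then $|q_n(0)|=\sqrt2$, $T_n=2^n$, and $|E(\psi_n)|\le T|E(\psi)|/T_n$. Moreover,
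\begin{equation}
\label{E:window}
\tfrac14(T_n-t)|q_n(t)|^4\le2T_n\qquad\text{for }T_n^-\le t\le T_n^{1/2}.
\end{equation}
In particular $|q_n|^4\le9$ on this interval when $n$ is large.

Let $I_n$ be the largest interval containing $0$, inside $\{|t|\le\frac12T_n^{1/2}\}$, on which $|q_n|\ge\frac12$. From now on $\mu$, $d$ and the modulation parameters refer to $\psi_n$. On $I_n$ we have $\frac23\le\mu\le8$. Proposition \ref{P:limits}(b) applies when the time origin is moved to any sequence of points of $I_n$. Hence $\sup_{I_n}d\to0$. So Lemma \ref{L:modulation} applies on $I_n$ with $\sigma=o(1)$, and $\lambda,\tilde\lambda\in[\frac12,9]$.

We claim that $\cE+b^2<T_n^{-1/4}$ at some point of $I_n$, for all large $n$. Suppose not. Then \eqref{E:mod2} gives $\partial_\tau(b/\tilde\lambda)\ge c(\cE+b^2)>0$ on $I_n$. Since $b=o(1)$, it follows that $\int_{I_n}(\cE+b^2)\,d\tau=o(1)$, and so $|I_n|=o(T_n^{1/4})$. Hence $|q_n|=\frac12$ at both endpoints of $I_n$. Thus $\tilde\lambda=8+o(1)$ at both endpoints, while $\tilde\lambda(0)=1+o(1)$. By \eqref{E:mod1},
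$$\int_{I_n\cap\{t<0\}}b\,d\tau=\log8+o(1),\qquad\int_{I_n\cap\{t>0\}}b\,d\tau=-\log8+o(1).$$
So $b$ is positive at some time and negative at a later one. This contradicts the monotonicity of $b/\tilde\lambda$, and proves the claim.

Let $t_n$, $\lambda_n$ and $\gamma_n$ be the time, scale and phase at the point just found, in the original variables. Then $\Omega_n$ is comparable to $T_n$, with absolute constants. Now \eqref{E:approach1} follows from $\|Q_b'-Q'\|\le C|b|$, and \eqref{E:approach2} follows from \eqref{E:window}.
\end{proof}

\section{Dispersing the ground state}
\label{S:kick}

This section contains the proof of Theorem \ref{T:kick}. We will use the elementary facts that $\Phi_X(t)$ increases in $X$ and in $|t|$, that
$$\log(1+|t|)\le\Phi_X(t)\le|t|,$$
and that $\Phi_X(t)\ge\frac12|t|$ for $|t|\le X$. The envelope of the wave is a product of the kind introduced by Ingham \cite{Ing}. Let $\sinc t=(\sin t)/t$.

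\begin{lemma}
\label{L:envelope}
Given $K\ge1$, fix an integer $\ell\ge4K+4$. For an integer $X\ge1$, let
$$G(t)=\prod_{j=1}^X\big(\sinc(t/j)\big)^{2\ell},\qquad\omega=4\ell\sum_{j=1}^X\frac1j .$$
Then $G\ge0$, $\int G^2\le\pi$, and the spectrum of $G$ lies in $[-\omega/2,\omega/2]$. With $C$ independent of $X$, we have $G\ge C^{-1}$ on $[-1,1]$ and
$$G+|G'|\le Ce^{-K\Phi_X}.$$
\end{lemma}

\begin{proof}
The first assertions follow from $0\le G\le\sinc^2$ and the fact that $\sinc(t/j)$ has spectrum $[-1/j,1/j]$. The lower bound follows from $\sum j^{-2}<\infty$.

We have $|\sinc(t/j)|\le\min(1,j/|t|)$. If $|t|\le eX$, the factors with $j\le|t|/e$ give $G\le e^{2\ell}e^{-2\ell|t|/e}$. If $|t|\ge eX$, then $G\le(X/|t|)^{2\ell X}\le e^{-\ell\Phi_X}$. In both cases $G\le Ce^{-\ell\Phi_X/2}$. Since $|\sinc'x|\le|x|$, the product rule gives $|G'|\le C|t|G^{1/2}$, and $|t|\le e^{\Phi_X}$.
\end{proof}

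\begin{proof}[Proof of Theorem \ref{T:kick}]
Constants may depend on $a$ and $K$, but not on $X$. We take $X$, and hence $\omega\sim4\ell\log X$, large. Define
\begin{equation}
\label{E:g}
g(t)=a\,\omega^{-1/4}G(t)\big(e^{-i\omega t}-ie^{-i(2\omega+1)t}\big).
\end{equation}
Its spectrum lies in $[-3\omega,-\omega/2]$. Let $\phi$ be given by \eqref{E:lift}, so that $\Tr\phi=g$. Then $\|\phi\|^2\le4\sqrt3\,\pi a^2\le25a^2$, and
\begin{equation}
\label{E:gbound}
|g|+\omega^{-1}|g'|\le C\omega^{-1/4}e^{-K\Phi_X}.
\end{equation}
This proves \eqref{E:kick1}. The function $\hat\phi$ is $C^2$ with compact support, so $\phi''$ and $x^2\phi$ are in $L^2$. Thus $u$ is an $H^1$ solution of finite variance. Let
$$q=u(0,\cdot),\qquad N=F(q),\qquad\tilde q=q-g=(U(t)V(t))(0).$$
The quantities $\|V+\phi\|^2$, $\|\partial_x(V+\phi)\|^2-\frac12|q|^4$ and $\|x(V+\phi)\|^2-2t^2|q|^4$ are conserved; see \eqref{E:pc}. Expand the squares, and apply \eqref{E:pairing} with $h=\phi$, $-\phi''$ and $x^2\phi$. For these, $\Tr h$ equals $g$, $ig'$ and $2itg+4it^2g'$. We obtain
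\begin{gather}
\label{E:dmass}
\frac d{dt}\|V\|^2=2\Im(N\bar g),\\
\label{E:denergy}
\Big|\frac d{dt}\big(\|\partial_xV\|^2-\tfrac12|q|^4\big)\Big|\le2|N||g'|,\\
\label{E:dpc}
\Big|\frac d{dt}\big(\|xV\|^2-2t^2|q|^4\big)\Big|\le8|N|\big(|tg|+t^2|g'|\big).
\end{gather}

\emph{Step 1: the solution while the wave passes.} Choose $C_1$ so that $|F(z_0+z)-F(z_0)|\le C_1|z|$ whenever $|z_0|=\sqrt2$ and $|z|\le1$. Put $K_0=C_1^2$, assume $K\ge4+2200K_0$, and define $L$ by
$$e^{K_0L}=\omega^{1/100}.$$
On $[t_-,L]$, which lies in $[-X,X]$, we have $e^{-K\Phi_X(t)}\le e^{-2K_0|t|}$. For $t\le L$, let
$$\rho=\one_{[t_-,L]}\big(\tilde q-\sqrt2e^{it}\big),\qquad D=\one_{[t_-,L]}\big(N-F(\sqrt2e^{it})\big).$$
Subtracting the equations \eqref{E:Volterra} for $u$ and for $e^{it}Q$ gives $\rho=k*D$ for $t\le L$. Now $\int|k(s)|e^{-K_0s}ds=(2C_1)^{-1}$. So as long as $|\rho|+|g|\le1$, we have
$$\sup e^{-K_0t}|\rho|\le\tfrac12\sup e^{-K_0t}(|\rho|+|g|).$$
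By continuity, $u$ exists up to time $L$, and on $[t_-,L]$
\begin{equation}
\label{E:rho}
|\rho|+|D|\le C\omega^{-1/4}e^{K_0t}\le C\omega^{-1/4+1/100}.
\end{equation}
Since $\|k-k(\cdot-s)\|_{L^1}\le Cs^{1/2}$, we also get
\begin{equation}
\label{E:Holder}
|\rho(t)-\rho(t-s)|\le C\omega^{-1/4}s^{1/2}e^{K_0t}\qquad\text{for }0<s\le1,\ t\le L .
\end{equation}

\emph{Step 2: loss of mass.} Let $P$ be a fixed polynomial in $\tilde q$ and its conjugate, let $j\in\{1,2,3\}$, and let $|\nu|\ge\omega$. We claim that
\begin{equation}
\label{E:osc}
\Big|\int_{t_-}^LP\,G^je^{i\nu t}\,dt\Big|\le C\omega^{-3/4}.
\end{equation}
Let $B=\one_{[t_-,L]}PG^j$ and $s=\pi/|\nu|$. A shift by half a period bounds the integral by $\frac12\|B-B(\cdot-s)\|_{L^1}$. By \eqref{E:Holder} and Lemma \ref{L:envelope}, this is at most $C(s+\omega^{-1/4}s^{1/2})$, which proves \eqref{E:osc}.

Since $q=\tilde q+g$, we have
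$$\Im(N\bar g)=|q|^2\Im(\tilde q\bar g)=\Im\big(|\tilde q|^2\tilde q\,\bar g+\tilde q^2\bar g^2+\tilde q\,\bar g^2g\big).$$
Insert \eqref{E:g}. All exponentials in $\bar g$ and $\bar g^2$ have frequency at least $\omega$. The same is true for $\bar g^2g$, except for the single term $-ia^3\omega^{-3/4}G^3e^{-it}$. Every term carries at least one factor $\omega^{-1/4}$, so by \eqref{E:osc} the oscillating terms contribute $O(\omega^{-1})$ to the integral over $[t_-,L]$. In the exceptional term we may replace $\tilde q$ by $\sqrt2e^{it}$, with an error $O(\omega^{-1})$ by \eqref{E:rho}. Since $\|V(t_-)\|^2=2$, \eqref{E:dmass} gives
\begin{equation}
\label{E:loss}
\|V(L)\|^2=2-m,\qquad m=2\sqrt2\,a^3\omega^{-3/4}\int_{t_-}^LG^3\,dt+O(\omega^{-1}).
\end{equation}
In particular $C^{-1}\omega^{-3/4}\le m\le C\omega^{-3/4}$.

\emph{Step 3: energy and variance at time $L$.} By \eqref{E:Volterra},
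$$V(L)=U(-L)e^{iL}Q+i\Tr^*D .$$
Let $B$ now denote $D$ or $tD$. By \eqref{E:rho}, $\|B\|_{L^2}+\|B\|_{L^\infty}\le CLe^{K_0L}\omega^{-1/4}$. By \eqref{E:gbound}, \eqref{E:rho} and \eqref{E:Holder}, for $0<s\le1$,
$$\|B-B(\cdot-s)\|_{L^2}\le CLe^{K_0L}\omega^{-1/4}\big(\min(1,\omega s)+s^{1/2}\big).$$
The term $s^{1/2}$ also accounts for the jumps at $t_-$ and $L$. Hence
$$\|B\|_{\dot H^{1/4}}^2=c\int_0^\infty\|B-B(\cdot-s)\|_{L^2}^2\frac{ds}{s^{3/2}}\le CL^2e^{2K_0L}.$$
From \eqref{E:Sigma} we conclude that
\begin{equation}
\label{E:atL}
\|\partial_xV(L)\|+\|xV(L)\|\le CL\,\omega^{1/100}\le\omega^{1/50}.
\end{equation}

\emph{Step 4: dispersion.} For $t\ge L$ we have $\Phi_X(t)\ge L/2$. So \eqref{E:gbound} and the choice of $K$ give $|g|+|g'|\le\omega^{-10}t^{-4}$. Suppose that $|q|\le\omega$ on $[L,t]$. Then the three quantities differentiated in \eqref{E:dmass}--\eqref{E:dpc} change by $O(\omega^{-7})$ on $[L,t]$, and $|q|^4=|\tilde q|^4+O(\omega^{-7}t^{-4})$. In particular $\|V\|^2\le2-m/2$. Applying \eqref{E:GN} to $e^{-ix^2/4t}U(t)V(t)$ gives
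$$2t^2|\tilde q|^4\le\tfrac12\|V\|^2\|xV\|^2\le(1-\tfrac14m)\|xV\|^2 .$$
By \eqref{E:dpc} and \eqref{E:atL}, $\frac14m\|xV\|^2\le\omega^{1/25}+1$. Since $\frac34+\frac1{25}=0.79$, we get
$$\|xV(t)\|^2\le C\omega^{0.79},\qquad|q(t)|^4\le C\omega^{0.79}t^{-2}.$$
This improves the assumption $|q|\le\omega$. So $u$ is global forward in time, and these bounds hold for all $t\ge L$. By \eqref{E:denergy}, also $\|\partial_xV\|^2\le C\omega^{0.79}$. Together with \eqref{E:loss}, this proves \eqref{E:kick3}. Finally, $|q|^4\le5$ on $[t_-,L]$ by \eqref{E:rho}, so
$$\int_{t_-}^\infty|q|^4\,dt\le5(\omega^{4/5}+L)+C\omega^{0.79}\le6\omega^{4/5}.\qedhere$$
\end{proof}

\section{Density of the scattering data}
\label{S:density}

We now deduce Theorem \ref{T:main} from Theorems \ref{T:approach} and \ref{T:kick}. Fix $M_0>0$. For $h\in L^2$ and $t\in\R$, define
$$\vartheta(h,t)=\sup|(\Psi(t')-\Psi(t),h)|,$$
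where the supremum is over all $t'\ge t$ and all solutions on $[t,t']$ of mass at most $M_0$. When $\vartheta(h,t)$ is small, the component of a solution along the free wave with data $h$ cannot be reabsorbed after time $t$. By \eqref{E:pairing} and Lemma \ref{L:flux},
\begin{equation}
\label{E:theta}
\vartheta(h,t)\le CM_0^{1/2}\int_t^\infty\big(|\Tr h|+|(\Tr h)'|\big)\,ds\qquad\text{for }h\in\cH .
\end{equation}
The quantity $\vartheta$ is unchanged if a scaling, a time translation or a phase rotation is applied both to the free wave and to the time $t$.

\begin{proposition}[forced emission]
\label{P:emission}
Let $\psi_0\in H^1$ with $T_+(\psi_0)<\infty$, and let $0<a\le\frac1{20}$. There are $\phi_n\in L^2$ with $\|\phi_n\|\le5a$, times $0\le t_n'<T_+(\psi_0+\phi_n)$, and unit vectors $h_n\rightharpoonup0$ in $L^2$, such that the solutions $\psi_n^\flat$ with data $\psi_0+\phi_n$ satisfy
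$$|(\Psi_n^\flat(t_n'),h_n)|\ge1,\qquad\vartheta(h_n,t_n')\to0 .$$
\end{proposition}

\begin{proof}
Take $t_n,\lambda_n,\gamma_n,\Omega_n,\eps_n$ from Theorem \ref{T:approach}, and let $C_2$ be the absolute constant in \eqref{E:approach2}. Fix $K\ge C_*C_2+16C_*+1$ large enough for Theorem \ref{T:kick}. Apply that theorem with $X=\lceil\Omega_n\rceil$. We suppress the dependence of $X,\omega,t_-,\phi,u,V$ on $n$. Note that
\begin{equation}
\label{E:sizes}
\Omega_n\ge e^{c\omega},\qquad\omega\le C\log(1/\lambda_n).
\end{equation}
We work with the rescaled solution
$$\psi_n(x,t)=\lambda_n^{1/2}e^{i(t_--\gamma_n)}\psi\big(\lambda_nx,\;t_n+\lambda_n^2(t-t_-)\big).$$
It is defined from the time $t_0=t_--t_n/\lambda_n^2$ on, and $\psi_n(t_-)=e^{it_-}Q+\eps$ with $\eps=e^{it_-}\eps_n$. Let $\psi^\flat$ be the solution with $\Psi^\flat(t_0)=\Psi_n(t_0)+\phi$. In the original variables its initial value is $\psi_0+\phi_n$, with $\|\phi_n\|=\|\phi\|\le5a$.

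\emph{Step 1: before the wave arrives.} By \eqref{E:approach2}, for $t_0\le t\le t_-$,
$$\int_t^{t_-}|q_n|^4\le C_2\Omega_n\log\Big(1+\frac{t_--t}{\Omega_n}\Big)\le C_2\Phi_X(t).$$
Apply Lemma \ref{L:stability} to $\psi_n$ on $[t_0,t_-]$. By \eqref{E:kick1},
$$\eta\le C\big\|e^{-(16C_*+1)\Phi_X}\big\|_{L^4(t\le t_-)}\le Ce^{-8C_*\omega^{4/5}}.$$
So $\psi^\flat$ exists up to time $t_-$, and
$$\Psi^\flat(t_-)=U(-t_-)u(t_-)+U(-t_-)\eps+r,\qquad\|r\|\le Ce^{-8C_*\omega^{4/5}}.$$

\emph{Step 2: comparison with $u$.} Let $t_+=\omega^{15}$. The norm $\|\eps\|$ is bounded, so \eqref{E:GN} and \eqref{E:approach1} give $|\Tr(U(-t_-)\eps)|\le C\Omega_n^{-1/16}$ at all times. Apply Lemma \ref{L:stability} to $u$ on $[t_-,t_+]$, with the perturbation $U(-t_-)\eps+r$. By \eqref{E:kick2} and \eqref{E:sizes},
$$\eta\le Ce^{6C_*\omega^{4/5}}\big(\omega^4\Omega_n^{-1/16}+e^{-8C_*\omega^{4/5}}\big)\to0 .$$
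So $\psi^\flat$ exists up to time $t_+$, and in $L^2$
\begin{equation}
\label{E:final}
\Psi^\flat(t_+)=V(t_+)+\phi+U(-t_-)\eps+o(1).
\end{equation}

\emph{Step 3: the emitted wave.} Write $V=V(t_+)$ and $R=\omega^2$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define $h\in\cH$ by
$$\hat h(\xi)=\big(\chi(\xi/R)-\chi(R\xi)\big)\,\widehat{\chi(\cdot/R)V}(\xi).$$
By \eqref{E:kick3} and the bound $\|\hat V\|_{L^\infty}^2\le C\|V\|\|xV\|$, we have $\|h-V\|\le C\omega^{-1/2}$. Thus $\|h\|\to\sqrt2$.

The function $\hat h$ is supported in $R^{-1}\le|\xi|\le2R$, and $\|\partial_\xi^j\hat h\|_{L^2}\le CR^j$ for $j\le2$. Two integrations by parts in $\Tr h(t)=\frac1{2\pi}\int e^{-it\xi^2}\hat h\,d\xi$ give $|\Tr h|+|(\Tr h)'|\le CR^7t^{-2}$. By \eqref{E:theta},
$$\vartheta(h,t_+)\le C\omega^{14}/t_+\to0 .$$
Also $|(U(-t_-)\eps,h)|\le R\|\eps'\|\|h\|\to0$. Hence \eqref{E:final} gives
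$$\frac{|(\Psi^\flat(t_+),h)|}{\|h\|}\ge\sqrt2-5a-o(1)\ge1$$
for large $n$. Let $h_n$ and $t_n'$ correspond to $h/\|h\|$ and $t_+$ in the original variables. Then $\hat h_n$ is supported in $|\xi|\ge\omega^{-2}\lambda_n^{-1}$, and this bound tends to infinity by \eqref{E:sizes}. So $h_n\rightharpoonup0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:stability}, the set $\{T_+>1\}$ is open in $L^2$. We show that it is dense. Suppose instead that $T_+\le1$ on an open ball $\mathcal B\subset L^2$. Let $M_0$ be a bound for the mass on $\mathcal B$.

Say that $\psi_0\in\mathcal B$ has \emph{$r$ emissions} if there are unit vectors $h^1,\dots,h^r\in L^2$ and times $t^1,\dots,t^r\in[0,T_+(\psi_0))$ such that
\begin{equation}
\label{E:emissions}
|(h^i,h^j)|\le2^{-i-j}\quad(i\neq j),\qquad|(\Psi(t^j),h^j)|>\tfrac12+\vartheta(h^j,t^j).
\end{equation}
Every element of $\mathcal B$ has $0$ emissions. If \eqref{E:emissions} holds, then at the time $t=\max_jt^j$ we have $|(\Psi(t),h^j)|>\frac12$ for all $j$. The Gram matrix of the $h^j$ has norm at most $\frac32$. Hence $r/4\le\frac32M_0$.

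Let $r$ be the largest number of emissions that occurs in $\mathcal B$, and fix vectors and times that realize it for some element of $\mathcal B$. By Lemma \ref{L:stability}, the data in $\mathcal B$ that satisfy \eqref{E:emissions} with these vectors and times form a nonempty open set. This set contains the closed ball of radius $5a$ about some $\psi_0\in H^1$, for some $0<a\le\frac1{20}$.

Since $T_+(\psi_0)\le1$, Proposition \ref{P:emission} applies. Each $\psi_0+\phi_n$ lies in $\mathcal B$ and retains the $r$ given emissions. For large $n$, we may add $h^{r+1}=h_n$ and $t^{r+1}=t_n'$ to the list, because $h_n\rightharpoonup0$ and $\vartheta(h_n,t_n')\to0$. This gives $r+1$ emissions, a contradiction.

Thus $\{T_+>1\}$ is open and dense. Multiplication by $e^{-ix^2/4}$ is unitary on $L^2$. So by Lemma \ref{L:pc}, the set $\cS_+$ of data whose solutions are global forward in time with $q\in L^4(0,\infty)$ is open and dense. By time reversal, $\cS=\cS_+\cap\{\psi_0:\overline{\psi_0}\in\cS_+\}$. This is an intersection of two open dense sets, and so is open and dense.
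\end{proof}

\end{document}
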